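# Prescribed monodromy with prescribed branch points or prescribed bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gallo, Kapovich and Marden showed that every non-elementary representation of a closed surface group in $\mathrm{PSL}_2(\mathbb C)$ is the monodromy of a projective structure with at most one branch point. We show that the position of the branch point, or of any branch divisor of the correct parity, can be prescribed as an arbitrary holomorphic function of the complex structure, over any open subset of Teichmüller space. One known family of representations in genus two must be excluded. A similar statement holds with a prescribed holomorphic bundle. In particular, an irreducible $\mathrm{SL}_2(\mathbb C)$-representation is the monodromy of a holomorphic connection on the trivial bundle over some Riemann surface if and only if it is non-elementary.

## 1. Introduction

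Let $S$ be a closed oriented surface of genus $g\ge2$. Write $\pi=\pi_1(S)$, $\mathrm{Mod}$ for the mapping class group, $\mathcal T$ for Teichmüller space, and $\mathcal C\to\mathcal T$ for the universal curve. For $\rho:\pi\to\mathrm{PSL}_2(\mathbb C)$, define the *sign* $\varepsilon(\rho)$ to be $+1$ if $\rho$ lifts to $\mathrm{SL}_2(\mathbb C)$, and $-1$ otherwise. A branched projective structure has *branch divisor* $\sum m_jp_j$ if its developing map has local degree $m_j+1$ at $p_j$ and is locally injective elsewhere.

### Previous results

* Gallo, Kapovich and Marden [GKM, Theorems 1.1.1 and 11.2.4] proved that a non-elementary $\rho$ is the monodromy of a projective structure with any given multiplicities $m_j$ satisfying $(-1)^{\sum m_j}=\varepsilon(\rho)$. They control neither the complex structure nor the positions of the branch points.
* Le Fils [LF1] found and repaired a gap in their proof, caused by the *pentagon representations*. These are the non-elementary representations in genus two that extend to the hyperelliptic orbifold group $\langle s_1,\dots,s_6\mid s_i^2,\ s_1\cdots s_6\rangle$ and kill exactly one $s_i$. They have sign $-1$. In [LF2] he determined the possible multiplicities for all representations, again without control of positions.
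* For *unbranched* structures, Baba and Gupta [BG] proved that the Riemann surfaces realizing a given liftable non-elementary $\rho$ are dense in the moduli space $\mathcal M_g$.
* In the language of bundles, the unbranched theorem realizes $\rho$ on a maximally unstable bundle [GKM, Theorem 11.3.3]. Ghys asked which representations are realized on the *trivial* bundle; see [CDHL]. Biswas, Dumitrescu, Heller and Heller [BDHH] realized some Fuchsian representations. Lin and Marković [LM] recently realized all *discrete faithful* ones, on a dense subset of $\mathcal M_g$. They deduced that every compact quotient $\mathrm{SL}_2(\mathbb C)/\Gamma$ receives nonconstant holomorphic maps from curves of every sufficiently large genus.

### New results

Call $\rho$ *admissible* if it is non-elementary and is not a pentagon representation. If $g\ge3$, or if $\rho$ lifts, this just means non-elementary.

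Let $U\subset\mathcal T$ be a nonempty open set, and suppose a class of differential equations is given on each $X\in U$. We say that $\rho$ is **densely realized** by this class if there is a sequence $\phi_n\in\mathrm{Mod}$ with the following property:

> For every nonempty open $V\subset U$ and all sufficiently large $n$, some equation of the class on some $X\in V$ has monodromy conjugate to $\rho\circ\phi_n$.

After a change of marking, these equations have monodromy $\rho$. Their underlying surfaces are therefore dense in the image of $U$ in $\mathcal M_g$. The definition asks for more than this, since one sequence of markings must work for every $V$.

**Theorem A (prescribed branch points).** *Let $p_1,\dots,p_k$, with $k\ge0$, be disjoint holomorphic sections of $\mathcal C$ over $U$, and let $m_1,\dots,m_k$ be positive integers. Every admissible $\rho$ with $\varepsilon(\rho)=(-1)^{\sum m_j}$ is densely realized by projective structures on $X$ with branch divisor exactly $\sum m_jp_j(X)$.*

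*In particular, the pointed curves carrying a structure with monodromy $\rho$ and these multiplicities are dense in $\mathcal M_{g,k}$. For $k=0$, the rays spanned by the Schwarzians of these structures, taken relative to the Fuchsian uniformization, are dense in the space of rays of quadratic differentials over $\mathcal M_g$.*

For admissible $\rho$, the cases $k=0$ and $k=m_1=1$ strengthen the existence statements in the two parts of [GKM, Theorem 1.1.1]. The case $k=0$ also strengthens [BG]. The exclusion of pentagon representations is necessary:

**Corollary B.** *Let $\rho$ be non-elementary and non-liftable. Then $\rho$ is the monodromy of a projective structure whose only branch point is simple and is a Weierstrass point. The branch point can instead be taken to be a non-Weierstrass point if and only if $\rho$ is not a pentagon representation.*

For a holomorphic principal $\mathrm{PSL}_2(\mathbb C)$-bundle $P$ on $X$, the *Hitchin map* is
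$$h:H^0(X,\mathrm{ad}P\otimes K)\to H^0(X,K^2),\qquad h(\Phi)=-\det\Phi .$$
The bundle is *very stable* if $h^{-1}(0)=\{0\}$. A general stable bundle is very stable [La].

**Theorem C (prescribed bundle).** *Let $U$ be connected, and let $(P_X)_{X\in U}$ be a holomorphic family of $\mathrm{PSL}_2(\mathbb C)$-bundles. Suppose that, for $X$ in a dense open subset of $U$, the bundle $P_X$ admits a holomorphic connection and its Hitchin map is dominant. Then every admissible $\rho$ with $\varepsilon(\rho)=(-1)^{w_2(P_X)}$ is densely realized by holomorphic connections on the $P_X$. The hypotheses hold for every family of very stable bundles.*

A *holomorphic $\mathfrak{sl}_2$-system* on $X$ is an equation $dY=AY$ with $A\in\mathfrak{sl}_2(\mathbb C)\otimes H^0(X,K)$. The next theorem answers Ghys's question for all irreducible representations.

**Theorem D (trivial bundle).** *An irreducible $\rho:\pi\to\mathrm{SL}_2(\mathbb C)$ is the monodromy of a holomorphic $\mathfrak{sl}_2$-system on some $X\in\mathcal T$ if and only if it is non-elementary. In that case it is densely realized by such systems over $\mathcal T$.*

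**Corollary E.** *Let $\Gamma\subset\mathrm{SL}_2(\mathbb C)$ be any non-elementary discrete subgroup, for example a cocompact lattice. For every $g\ge2$, the manifold $\mathrm{SL}_2(\mathbb C)/\Gamma$ contains irreducible compact curves of geometric genus exactly $g$. Their normalizations are dense in $\mathcal M_g$.*

We do not treat pentagon representations with prescribed divisors of degree at least three, or reducible representations in Theorem D.

### Method and credit

We move $\rho$ by mapping classes towards a measured foliation, and show that equations with a large parameter realize every representation near that foliation. This plan, including the use of minimality of the action on projective measured foliations, is that of [LM]. We change both steps.

First, the Schottky decompositions of [GKM] give the required accumulation without discreteness or faithfulness. Second, we replace the nonabelian Hodge theory of [LM] by trace coordinates and Brouwer's fixed point theorem. This argument applies to Schwarzian equations with apparent singularities and to non-liftable monodromy.

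The WKB estimate of Lemma 4 is classical in substance; compare [GMN], [D] and Mochizuki's appendix to [BDHH]. Lemma 2 is a variant of complex Fenchel–Nielsen coordinates; compare [Ka]. We prove both in the form needed.

## 2. Conventions and quoted results

Put $N=3g-3$. Let $\mathcal{MF}$ be the space of nonzero measured foliations, and let $i(\cdot,\cdot)$ be the intersection number. Let $\mathcal Q\to\mathcal T$ be the bundle of nonzero holomorphic quadratic differentials, and $\mathcal Q_U$ its restriction to $U$. For $q\in\mathcal Q$, write $X_q$ for the underlying surface and $F(q)$ for the vertical foliation, with transverse measure $|\mathrm{Re}\sqrt q|$.

We use the following known facts.

**(F1)** An admissible $\rho$ has a pants decomposition such that $\rho$ maps each pants group isomorphically onto a Schottky group [GKM, Part A], [LF1, Theorem 1.4].

**(F2)** $\mathrm{Mod}$ acts minimally on $\mathcal{MF}/\mathbb R_{>0}$ [FLP, Exposé 6].

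**(F3)** Let $c_1,\dots,c_N$ be a pants decomposition, with Dehn twists $T_j$. The set of $F\in\mathcal{MF}$ with all $x_j=i(F,c_j)>0$ is open and dense. Dehn–Thurston coordinates $(x,\tau)$ identify it with $\mathbb R_{>0}^N\times\mathbb R^N$. With a suitable sign convention, $T_j^{-1}$ adds $x_j$ to $\tau_j$ and fixes the other coordinates. For each simple closed curve $\gamma$, the function $i(\cdot,\gamma)$ is continuous, and is linear on each cone of a finite polyhedral decomposition. Moreover,
$$\lim_{n\to\infty} i(F,T_j^n\gamma)/n=i(F,c_j)\,i(c_j,\gamma).$$
See [FLP, Exposé 6 and Appendices A, C] and [PH].

**(F4)** The map $q\mapsto(X_q,F(q))$ is a homeomorphism $\mathcal Q\to\mathcal T\times\mathcal{MF}$ [HM].

**(F5)** Suppose $q$ has simple zeros, and let $\Sigma\to X_q$ be the double cover on which $\sqrt q$ is single valued. The class $[\sqrt q]$ in the anti-invariant cohomology $H^1_-(\Sigma,\mathbb R)\otimes\mathbb C\cong\mathbb C^{2N}$ gives local holomorphic coordinates on $\mathcal Q$ near $q$ [HM], [V].

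**(F6)** A projective structure with branch divisor $D$ has monodromy of sign $(-1)^{\deg D}$. Its developing section in the associated flat $\mathbb P^1$-bundle has self-intersection $2-2g+\deg D$ [GKM, Proposition 11.2.2 and Corollary 11.2.3].

Let $\ell_\rho(\gamma)\ge0$ be the logarithm of the spectral radius of a lift of $\rho(\gamma)$ to $\mathrm{SL}_2(\mathbb C)$. As either side tends to $+\infty$,
$$\log|\operatorname{tr}\rho(\gamma)|=\ell_\rho(\gamma)+o(1).$$
We say that $\rho_n\to F\in\mathcal{MF}$ *at scale* $t_n$ if $t_n\to\infty$ and $\ell_{\rho_n}(\gamma)/t_n\to i(F,\gamma)$ for every essential simple closed curve $\gamma$.

Fix a point $o\in S$. From now on, a *lift* $\tilde\rho$ of $\rho$ means a homomorphism $\pi_1(S\setminus o)\to\mathrm{SL}_2(\mathbb C)$ covering $\rho$. Such lifts always exist, and they send a loop around $o$ to $\varepsilon(\rho)I$. When $\varepsilon(\rho)=1$ they are the usual lifts. Traces of curves on $S$ are computed using fixed representatives that miss $o$. Changing the representative changes at most the sign of the trace.

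## 3. The orbit accumulates at every foliation

**Lemma 1.** *If $\rho$ is admissible and $F\in\mathcal{MF}$, there are $\phi_n\in\mathrm{Mod}$ such that $\rho\circ\phi_n\to F$ at some scale.*

*Proof.* The set of such $F$ is invariant under $\mathrm{Mod}$ and under scaling. It is closed, by a diagonal argument over the countably many simple closed curves. By (F2), it suffices to show that it is nonempty.

Let $a_1,\dots,a_N$ be a pants decomposition as in (F1), and let $T$ be the product of the Dehn twists about the $a_j$. We claim that for every essential simple closed curve $\gamma$,
$$\ell_\rho(T^n\gamma)/n\longrightarrow\sum_j\ell_\rho(a_j)\,i(a_j,\gamma).\tag{1}$$
This says that $\rho\circ T^n$ converges at scale $n$ to the nonzero weighted multicurve $\sum\ell_\rho(a_j)a_j$, and so proves the lemma.

If $\gamma$ is one of the $a_j$, then (1) is clear. Otherwise, make all curves geodesic for a hyperbolic metric. In the universal cover, the axis of $\gamma$ crosses successive lifts $C_1,C_2,\dots$ of the pants curves, with $C_{r+1}=\gamma C_1$ for $r=\sum_j i(a_j,\gamma)$. There are generators $h_j$ of the stabilizers of the $C_j$, with $h_{r+1}=\gamma h_1\gamma^{-1}$, such that $T^n\gamma$ is conjugate to
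$$h_1^nh_2^n\cdots h_r^n\,\gamma .$$
Indeed, consider the lift of $T^n$ fixing the complementary region just before $C_1$. Away from the twisting annuli, it acts on the region just after $C_j$ by $h_1^n\cdots h_j^n$.

The lines $C_j$ and $C_{j+1}$ are distinct boundary components of one lifted pair of pants. Hence $\rho(h_j)$ and $\rho(h_{j+1})$ are noncommuting elements of a Schottky group. They are therefore loxodromic and have no common fixed point.

Let $H_j,G\in\mathrm{SL}_2(\mathbb C)$ represent $\rho(h_j),\rho(\gamma)$, and let $\lambda_j$ be the eigenvalue of $H_j$ with $|\lambda_j|>1$. Then $\lambda_j^{-n}H_j^n\to v_j\xi_j$, where the vector $v_j$ spans the attracting line and the covector $\xi_j$ has the repelling line as its kernel. Consequently
$$\frac{\operatorname{tr}(H_1^n\cdots H_r^nG)}{(\lambda_1\cdots\lambda_r)^n}\longrightarrow \xi_1(v_2)\cdots\xi_{r-1}(v_r)\,\xi_r(Gv_1).$$
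Since $Gv_1$ spans the attracting line of $\rho(h_{r+1})$, no factor vanishes. Taking logarithms gives (1). ∎

## 4. Trace coordinates

Fix for the rest of the paper a pants decomposition $c_1,\dots,c_N$ in which each nonseparating curve lies in a one-holed torus bounded by another pants curve. It is unrelated to the decomposition in (F1).

A *dual system* consists of simple closed curves $\delta_1,\dots,\delta_N$ such that $\delta_j$ is disjoint from $c_l$ for $l\ne j$, and $e_j:=i(c_j,\delta_j)$ equals $1$ if $c_j$ is nonseparating and $2$ if it is separating. Put $\delta_j^\pm=T_j^{\pm1}\delta_j$.

Call a representation *regular* for the dual system if:

* every $c_j$ has loxodromic image;
* the restriction to every pair of pants is irreducible;
* $|\operatorname{tr}\delta_j^+|>|\operatorname{tr}\delta_j^-|$ for every $j$.

**Lemma 2.** *Let $\tilde\rho,\tilde\rho'$ be lifts of regular representations of the same sign. If they have equal traces on all $c_j$ and all $\delta_j$, then they are conjugate.*

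*Proof.* Regard the lifts as local systems on $S\setminus o$. An irreducible pair $A,B\in\mathrm{SL}_2(\mathbb C)$ is determined up to conjugacy by $\operatorname{tr}A$, $\operatorname{tr}B$ and $\operatorname{tr}AB$. So the two local systems are isomorphic on each pair of pants. This includes the one containing $o$, because their scalar monodromies around $o$ agree.

Therefore $\tilde\rho'$ is obtained from $\tilde\rho$ by changing the gluing along each $c_j$ by a matrix $D_j=\mathrm{diag}(s_j,s_j^{-1})$, written in an eigenbasis of $\tilde\rho(c_j)$. Put $u_j=s_j^{e_j}$. It suffices to prove that every $u_j=1$. Indeed, regluing by $-I$ along a separating curve is undone by the automorphism $-I$ on one side.

Fix $j$ and drop the index. Since $\delta$ misses the other pants curves, its trace is affected only by the regluing along $c$.

Suppose $c$ is nonseparating, and let $B=\tilde\rho(\delta)$. The new trace is $\operatorname{tr}(DB)=B_{11}u+B_{22}u^{-1}$. The adjacent pants group is generated by $c$ and $\delta c\delta^{-1}$. By irreducibility, $B$ sends no eigenline of $\tilde\rho(c)$ to an eigenline. Thus $B_{11}B_{22}\ne0$.

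Suppose $c$ is separating. Then $\delta=ab$, where $a$ and $b$ are loops in the two adjacent pants, and each of them together with $c$ generates the corresponding pants group. By irreducibility, their matrices $A,B$ have nonzero off-diagonal entries. The new trace is
$$\operatorname{tr}(ADBD^{-1})=A_{21}B_{12}\,u+(A_{11}B_{11}+A_{22}B_{22})+A_{12}B_{21}\,u^{-1}.$$

In both cases the new trace has the form
$$y(u)=\alpha u+\beta+\alpha'u^{-1},\qquad\alpha\alpha'\ne0.$$
Up to sign, the new traces of $\delta^+$ and $\delta^-$ are $y(\mu u)$ and $y(\mu^{-1}u)$, where $\mu=\lambda^{e}$ for one of the eigenvalues $\lambda$ of $\tilde\rho(c)$.

By hypothesis $y(u)=y(1)$. If $u\ne1$, then $u=\alpha'/\alpha$, and so $y(uv)=y(v^{-1})$ for all $v$. Taking $v=\mu^{\pm1}$ shows that passing from $\tilde\rho$ to $\tilde\rho'$ interchanges $|\operatorname{tr}\delta^+|$ and $|\operatorname{tr}\delta^-|$. This is impossible, since both representations are regular. ∎

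## 5. Good quadratic differentials

A smooth closed curve in $X_q$ is *$q$-transverse* if it avoids the zeros of $q$ and is everywhere transverse to $F(q)$. It need not be embedded. Along such a curve $\gamma$ there is a unique branch of $\sqrt q$ with $\mathrm{Re}\sqrt q(\dot\gamma)>0$. Using this branch, put
$$Z_\gamma(q)=\int_\gamma\sqrt q .$$

Transport $\gamma$ to nearby surfaces by a smooth local trivialization of $\mathcal C$. It stays transverse, so $Z_\gamma$ is defined near $q$. If $q$ has simple zeros, then $Z_\gamma$ is the period of a closed curve on $\Sigma$. It is therefore a linear function *with real coefficients* of the coordinates in (F5). Also,
$$\mathrm{Re}\,Z_\gamma(q)=i(F(q),\gamma)>0.\tag{2}$$
This is the standard fact that a transverse curve minimizes transverse measure in its homotopy class: its lift maps locally injectively, hence onto a geodesic, in the dual tree.

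Call $q$ *good* if it has simple zeros and there is a dual system with the following properties.

* **(G1)** All the curves $c_j,\delta_j,\delta_j^\pm$ have $q$-transverse representatives.
* **(G2)** The map $Z=(Z_{c_1},\dots,Z_{c_N},Z_{\delta_1},\dots,Z_{\delta_N})$ is a local biholomorphism at $q$.
* **(G3)** For $F=F(q)$, we have $i(F,\delta_j^+)>i(F,\delta_j^-)$ for all $j$. Moreover, $i(F,c)\pm i(F,c')\pm i(F,c'')\ne0$ for all choices of signs, whenever $c,c',c''$ are the three boundary curves of a pair of pants, listed with repetition.

**Lemma 3.** *Good differentials form a dense open subset of $\mathcal Q$.*

*Proof.* The conditions are open. By (F3) and (F4), there is a dense open set of $q$ that have simple zeros, have all $i(F(q),c_j)>0$, and satisfy the second part of (G3). A differential has only countably many saddle connections. So, after multiplying $q$ by $e^{i\theta}$ with $\theta$ arbitrarily small, we may also assume that none is vertical. We show that such a $q$ is good.

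*Transverse representatives.* Represent an essential closed curve by a geodesic for the flat metric $|q|$. Suppose first that it avoids the zeros. It is not vertical, since otherwise it would lie in a cylinder bounded by vertical saddle connections. So it is transverse.

Otherwise, the geodesic is a chain of nonvertical saddle connections, making angles at least $\pi$ on both sides at each zero. At a simple zero, the three vertical rays bound three sectors of angle $\pi$. The incoming and outgoing segments must lie in different open sectors, and any two sectors are adjacent.

In the coordinate $\zeta=\int\sqrt q$, these two sectors and their common ray form a disc slit along one vertical radius. The curve is a graph over the $\mathrm{Re}\,\zeta$ axis passing through $0$. Replace it near $0$ by a smooth graph crossing the other vertical radius. Doing this at each passage through a zero gives a transverse representative. Thus (G1) holds for every dual system.

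*Choice of the dual system.* Start with any dual system $(\delta_j^0)$, and write $f_j(x,\tau)=i(F,\delta_j^0)$ in the coordinates of (F3). For $l\ne j$, the twist $T_l$ fixes $\delta_j^0$, so $f_j$ is periodic in $\tau_l$. Since $f_j$ has finitely many linear pieces, it is independent of $\tau_l$.

Regard $f_j$ as a function of $(x,\tau_j)$. The finitely many walls that are not parallel to the $\tau_j$-axis lie in a region $|\tau_j|\le C|x|$. Hence $f_j$ is affine in $\tau_j$ for $\tau_j>C|x|$. By the limit formula in (F3), its slope there is $e_j$. So on this region
$$f_j=e_j\tau_j+\eta_j(x),$$
with $\eta_j$ continuous.

Put $\delta_j=T_j^n\delta_j^0$ with $n$ large. For all $F$ near $F(q)$ we then have
$$i(F,\delta_j)=e_j(\tau_j+nx_j)+\eta_j(x),\qquad i(F,\delta_j^\pm)=i(F,\delta_j)\pm e_jx_j .$$
This gives (G3). It also shows that $F\mapsto(i(F,c_j),i(F,\delta_j))_j$ is a local homeomorphism near $F(q)$.

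By (2) and (F4), the map $\mathrm{Re}\,Z$ is therefore open near $q$. In period coordinates $w$ we have $Z=Mw$ for a real square matrix $M$. Since $\mathrm{Re}\,Z=M\,\mathrm{Re}\,w$ is open, $M$ is invertible. This gives (G2). ∎

## 6. The realization theorem

Let $W\subset\mathcal Q$ be open and connected, and let $\mathcal C_W\to W$ be the pulled-back universal curve. Let $\mathcal D\subset\mathcal C_W$ be a finite, possibly empty, union of disjoint holomorphic sections.

A **WKB family** over $W$ consists of a cover of $\mathcal C_W\setminus\mathcal D$ by charts with fibre coordinates $z_\alpha$, matrices $A_\alpha(z_\alpha,q,\hbar)\in\mathfrak{sl}_2(\mathbb C)$, and a $\mathrm{PSL}_2(\mathbb C)$-valued cocycle $g_{\alpha\beta}(z,q,\hbar)$. These data must be holomorphic in all variables, for $\hbar$ in a disc containing $0$, and must satisfy:

* **(W1)** For $\hbar\neq0$, the cocycle glues the systems $\hbar\,dY/dz_\alpha=A_\alpha Y$ into a flat $\mathrm{PSL}_2(\mathbb C)$-connection on $X_q\setminus\mathcal D_q$, with trivial monodromy around each point of $\mathcal D_q$.
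* **(W2)** $-\det A_\alpha(z_\alpha,q,0)\,dz_\alpha^2=q$.

Let $\rho_{q,\hbar}:\pi\to\mathrm{PSL}_2(\mathbb C)$ be the monodromy. By continuity its sign is constant, and we call it the *sign of the family*. Fix $\hbar\ne0$ and let $q$ range over a small ball. Then $\rho_{q,\hbar}$ can be chosen continuous in $q$. Since the ball is simply connected, there is also a continuous family of lifts $\tilde\rho_{q,\hbar}$.

**Lemma 4.** *Let $q_0\in W$ and let $\gamma$ be $q_0$-transverse. There are a closed ball $B$ about $q_0$ and a constant $C$ such that, for all large real $t$ and any continuous choice of lifts over $B$,*
$$\operatorname{tr}\tilde\rho_{q,1/t}(\gamma)=\exp\big(tZ_\gamma(q)+E_t(q)\big)\qquad(q\in B),$$
*where $E_t:B\to\mathbb C$ is continuous and $|E_t|\le C$.*

*Proof.* Perturb $\gamma$ to miss $\mathcal D_{q_0}$. Choose $B$ so that $\gamma$ remains transverse and misses $\mathcal D_q$ for $q\in B$. Pull the bundle back along $\gamma$ to $(\mathbb R/\mathbb Z)\times B\times[0,\hbar_0]$. It is smoothly trivial there, because the structure group is connected.

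The equation becomes $\hbar Y'=A(s,q,\hbar)Y$, with $A$ smooth and periodic in $s$. By (W2), the eigenvalues of $A(s,q,0)$ are $\pm a(s,q)$, where $a\,ds=\gamma^*\sqrt q$ and $\mathrm{Re}\,a\ge a_0>0$. The two eigenline bundles on $(\mathbb R/\mathbb Z)\times B$ are trivial. In a smooth periodic eigenframe of determinant one, and with $t=1/\hbar$, the equation reads
$$y'=\left[t\begin{pmatrix}a&0\\0&-a\end{pmatrix}+R\right]y .$$
The entries of $R$ are bounded by a constant $b$ independent of $s,q,t$. Let $M\in\mathrm{SL}_2(\mathbb C)$ be the time-one map.

The slope $r=y_2/y_1$ satisfies
$$r'=-2ta\,r+R_{21}+(R_{22}-R_{11})r-R_{12}r^2 .$$
For $\frac12\le|r|\le1$ and $t$ large, this gives $|r|'\le-ta_0+4b\le-1$. So solutions starting in the disc $|r|\le1$ stay in it, and $M$ maps that disc into $|r|\le\frac12$. Hence $M$ has a unique fixed point in the disc, and this point depends continuously on $q$.

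Let $r(s)$ be the corresponding periodic solution. Since $y_1'=(ta+R_{11}+R_{12}r)y_1$, the associated eigenvalue of $M$ is
$$\Lambda=\exp\Big(tZ_\gamma(q)+\int_0^1(R_{11}+R_{12}r)\,ds\Big).$$
The integral is continuous in $q$ and bounded by $2b$. For large $t$ we have $|\Lambda|\ge2$, so the principal logarithm of $1+\Lambda^{-2}$ is continuous and bounded.

Finally, $\operatorname{tr}\tilde\rho_{q,1/t}(\gamma)=\pm\Lambda(1+\Lambda^{-2})$. The sign is constant on $B$ by continuity, and it contributes $0$ or $\pi i$ to $E_t$. ∎

**Proposition 5.** *Consider a WKB family over $W$, and let $q_0\in W$ be good. Let $\rho_n$ be representations with the sign of the family, such that $\rho_n\to F(q_0)$ at scale $t_n$. Then there are $q_n\to q_0$ such that $\rho_{q_n,1/t_n}$ is conjugate to $\rho_n$ for all large $n$.*

*More precisely, given any lifts $\tilde\rho_n$ and any continuous lifts $\tilde\rho_{q,1/t_n}$ on a fixed neighbourhood of $q_0$, one can arrange that $\tilde\rho_{q_n,1/t_n}$ is conjugate to $\tilde\rho_n$.*

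*Proof.* Take a dual system satisfying (G1)–(G3), and list the curves $c_j,\delta_j$ as $\gamma_1,\dots,\gamma_{2N}$. Using (G2), identify a neighbourhood of $q_0$ with a closed ball $B\subset\mathbb C^{2N}$ centred at $z_0=Z(q_0)$. Take it so small that Lemma 4 applies on $B$ to every curve in (G1). For $z\in B$, the traces of the $\gamma_l$ under $\tilde\rho_{z,1/t_n}$ are then the componentwise exponentials of
$$t_nz+E_n(z),$$
where the maps $E_n:B\to\mathbb C^{2N}$ are continuous and uniformly bounded.

By (2) and the hypothesis on $\rho_n$,
$$t_n^{-1}\log|\operatorname{tr}\tilde\rho_n(\gamma_l)|\longrightarrow\mathrm{Re}\,z_{0,l}.$$
Write $\operatorname{tr}\tilde\rho_n(\gamma_l)=\exp(t_n\zeta_{n,l})$. The number $\zeta_{n,l}$ is determined only modulo $2\pi i/t_n$, so we may choose it with
$$|\mathrm{Im}\,\zeta_{n,l}-\mathrm{Im}\,z_{0,l}|\le\pi/t_n .$$
Then $\zeta_n\to z_0$.

For large $n$, the continuous map $z\mapsto\zeta_n-E_n(z)/t_n$ sends $B$ into itself. By Brouwer's theorem it has a fixed point $z_n$, and necessarily $z_n\to z_0$. Let $q_n$ be the corresponding differential, and put $\tilde\sigma_n=\tilde\rho_{q_n,1/t_n}$. By construction, $\tilde\sigma_n$ and $\tilde\rho_n$ have equal traces on all $c_j$ and $\delta_j$.

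By Lemma 2, it remains to check that both are regular for large $n$. For both sequences, and for every curve $\gamma$ in (G1),
$$\ell(\gamma)/t_n\longrightarrow i(F(q_0),\gamma)>0 .$$
For $\tilde\rho_n$ this is the hypothesis. For $\tilde\sigma_n$ it follows from Lemma 4 and (2). So the $c_j$ are eventually loxodromic, and the trace inequalities follow from (G3).

Suppose the restriction to a pair of pants is reducible. The three boundary eigenvalues on an invariant line have product $\pm1$, so $\ell(c)\pm\ell(c')\pm\ell(c'')=0$ for some choice of signs. By (G3), this cannot happen for large $n$. ∎

**Theorem 6.** *Suppose a dense subset of $\mathcal Q_U$ is covered by the domains $W\subset\mathcal Q_U$ of a collection of WKB families of sign $\varepsilon$. Then every admissible $\rho$ of sign $\varepsilon$ is densely realized by the members of these families.*

*If the members are holomorphic $\mathfrak{sl}_2$-systems, the same holds for every non-elementary $\rho:\pi\to\mathrm{SL}_2(\mathbb C)$, with linear monodromy.*

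*Proof.* Let $\mathcal W$ be the set of good differentials lying in one of the domains. By Lemma 3, it is open and dense in $\mathcal Q_U$. Let $(V_l)$ be a countable base of nonempty open subsets of $U$. By (F4), each set $F(\mathcal W\cap\mathcal Q_{V_l})$ is open and dense in $\mathcal{MF}$. By Baire's theorem, some $F$ lies in all of them.

By Lemma 1, choose $\phi_n$ with $\rho\circ\phi_n\to F$. Let $V\subset U$ be nonempty and open. There is $q_0\in\mathcal W\cap\mathcal Q_V$ with $F(q_0)=F$. Proposition 5 realizes $\rho\circ\phi_n$ at points $q_n\to q_0$, and $X_{q_n}\in V$ for large $n$.

For the second assertion, the projectivization of $\rho$ has sign $+1$, so it is admissible. Apply the precise form of Proposition 5, taking $\rho\circ\phi_n$ and the linear monodromies of the systems as the lifts. ∎

## 7. Prescribed branch points

### The local condition

Let $m\ge1$, and consider near $z=0$ the equation
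$$u''=Qu,\qquad Q=\frac{m(m+2)}{4z^2}+\sum_{n\ge1}Q_nz^{n-2}.\tag{3}$$
Its exponents are $-m/2$ and $m/2+1$. A series $z^{-m/2}\sum_{n\ge0} u_nz^n$ with $u_0=1$ is a solution exactly when
$$n(n-m-1)\,u_n=\sum_{l=1}^nQ_lu_{n-l}\qquad(n\ge1).$$
These equations determine $u_1,\dots,u_m$. They are solvable for all $n$ if and only if
$$\Theta_m(Q_1,\dots,Q_{m+1}):=\sum_{l=1}^{m+1}Q_lu_{m+1-l}=0 .$$
The polynomial $\Theta_m$ is weighted homogeneous of weight $m+1$, where $Q_l$ has weight $l$.

When $\Theta_m=0$, the Frobenius method gives convergent solutions $z^{-m/2}(1+\cdots)$ and $z^{m/2+1}(1+\cdots)$. The local projective monodromy is then trivial, and the ratio of the solutions has local degree $m+1$.

**Lemma 7.** *If $\kappa\ne0$, the polynomial $b\mapsto\Theta_m(b,\kappa^2,0,\dots,0)$ has exactly $m+1$ roots, all simple.*

*Proof.* In (3), take $Q_1=b$, $Q_2=\kappa^2$ and all other $Q_n=0$. The substitution $u=z^{-m/2}e^{\kappa z}v$ gives
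$$zv''+(2\kappa z-m)v'-(m\kappa+b)v=0 .$$
For $v=\sum v_nz^n$, this says
$$(n+1)(n-m)\,v_{n+1}=\big(b+(m-2n)\kappa\big)v_n .$$
A solution with $v_0=1$ exists if and only if $\prod_{n=0}^m\big(b+(m-2n)\kappa\big)=0$. So the polynomial has exactly $m+1$ distinct roots. By homogeneity its degree is at most $m+1$, so the roots are simple. ∎

### Proof of Theorem A

Let $q_0\in\mathcal Q_U$ vanish at none of the points $p_j$. Such differentials are dense, since $K^2$ has no base points. We construct a WKB family near $q_0$ whose members are projective structures with branch divisor $\sum m_jp_j$.

Simultaneous uniformization provides a holomorphic family of unbranched projective structures on the fibres of $\mathcal C$. Use its charts as fibre coordinates. In these charts, a meromorphic quadratic differential $Q\,dz^2$ defines a global equation $u''=Qu$ on local $(-\frac12)$-differentials. The ratio of two independent solutions has Schwarzian $-2Q$.

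Near $X_{q_0}$, choose such a coordinate $z_j$ centred at each $p_j(X)$. Since $H^1(X,K^2)=0$, the principal parts of a meromorphic quadratic differential can be prescribed freely. By Grauert's theorem this can be done holomorphically in $X$. So we may choose holomorphic families of differentials as follows:

* $Q_*$ has principal part $\frac{m_j(m_j+2)}{4z_j^2}\,dz_j^2$ at each $p_j$, and no other poles;
* $\psi_j$ has principal part $z_j^{-1}dz_j^2$ at $p_j$, and no other poles.

For $b\in\mathbb C^k$, put
$$Q=\hbar^{-2}q+\hbar^{-1}\sum_jb_j\psi_j+Q_* .\tag{4}$$
Expand $Q$ at $p_j$ as in (3). The functions $\hbar^nQ_n$, for $n\geq 1$, are holomorphic in $(q,b,\hbar)$, including at $\hbar=0$. Their values at $\hbar=0$ are
$$b_j,\quad q(p_j),\quad0,\quad0,\ \dots,$$
where $q(p_j)$ is computed in the coordinate $z_j$.

By homogeneity, the condition $\Theta_{m_j}=0$ at $p_j$ is equivalent, for $\hbar\ne0$, to
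$$\Theta_{m_j}(\hbar Q_1,\hbar^2Q_2,\dots,\hbar^{m_j+1}Q_{m_j+1})=0 .$$
These are $k$ holomorphic equations in $(q,b,\hbar)$. At $\hbar=0$ they decouple into
$$\Theta_{m_j}(b_j,q(p_j),0,\dots,0)=0\qquad(1\le j\le k).$$
By Lemma 7 and the implicit function theorem, they have a holomorphic solution $b(q,\hbar)$ near $(q_0,0)$. Substitute it into (4). For $\hbar\ne0$, the equation $u''=Qu$ now defines a projective structure with branch divisor exactly $\sum m_jp_j(X_q)$.

Away from the $p_j$, put $Y=(u,\hbar u')^{\mathsf T}$. Then
$$\hbar Y'=\begin{pmatrix}0&1\\ \hbar^2Q&0\end{pmatrix}Y,\qquad g_{\alpha\beta}=\pm\begin{pmatrix}\chi&0\\ \hbar\chi'\chi^{-2}&\chi^{-1}\end{pmatrix},$$
where $\chi=(dz_\alpha/dz_\beta)^{1/2}$ and $\chi'=d\chi/dz_\beta$. These data are holomorphic at $\hbar=0$, where $\hbar^2Q$ equals $q$. They form a WKB family, whose sign is $(-1)^{\sum m_j}$ by (F6). Theorem 6 gives dense realization.

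Any $k$ distinct points of a fibre of $\mathcal C$ lie on disjoint local holomorphic sections. This gives density in $\mathcal M_{g,k}$.

Finally, let $k=0$ and let $q_0$ be good. Lemma 1 and Proposition 5 give structures on $X_{q_n}$, with $q_n\to q_0$, whose monodromies lie in the $\mathrm{Mod}$-orbit of $\rho$. Their Schwarzians relative to the Fuchsian uniformization are $-2t_n^2q_n+O(1)$. The corresponding rays converge to the ray of $-q_0$. Good differentials are dense, so the last assertion follows. ∎

### Proof of Corollary B

The Weierstrass points form an analytic hypersurface in $\mathcal C$ that is finite and surjective over $\mathcal T$. It therefore has a holomorphic section over some open set. Its complement also has local sections. If $\rho$ is not a pentagon representation, apply Theorem A to each kind of section.

Now let $\rho$ be a pentagon representation. By [LF1], it is the monodromy of a structure with one simple branch point. Consider any such structure, on a surface $X$ and with branch point $p$. We show that $p$ is a Weierstrass point.

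Let $\iota$ be the hyperelliptic involution of $X$. Since $\rho$ extends to the orbifold group, $\iota$ preserves the conjugacy class of $\rho$. So the structure and its pullback by $\iota$ give holomorphic sections $\sigma,\sigma'$ of the same flat $\mathbb P^1$-bundle. By (F6), $\sigma^2=\sigma'^2=-1$.

The difference of two sections is homologous to a multiple of the fibre. Hence $(\sigma-\sigma')^2=0$, and so $\sigma\cdot\sigma'=-1$. Distinct irreducible curves intersect nonnegatively, so $\sigma=\sigma'$. The two structures therefore have the same branch point, which means $\iota(p)=p$. ∎

## 8. Prescribed bundles

### Proof of Theorem C

Restrict to the dense open subset of $U$ on which the hypotheses hold and the dimensions of $H^0$ and $H^1$ of $\mathrm{ad}P_X\otimes K$ are locally constant. By Grauert's theorem, these spaces form holomorphic vector bundles $\mathcal H^0$ and $\mathcal H^1$.

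Over a small polydisc, the obstruction to a relative holomorphic connection is a section of $\mathcal H^1$. Its value at $X$ is the Atiyah class of $P_X$, which vanishes by hypothesis. So there is locally a holomorphic family of connections $\nabla_X$ on $P_X$.

For each $X$, the Hitchin map is a dominant polynomial map. Hence a dense set of $q_0\in H^0(X,K^2)$ are images of points at which its differential is onto. At such a point, the total Hitchin map from $\mathcal H^0$ to the bundle of quadratic differentials is a submersion. It therefore has a holomorphic local section $q\mapsto\Phi(q)$, defined on a neighbourhood of $q_0$ in $\mathcal Q$. The connections
$$\nabla_{X_q}-\hbar^{-1}\Phi(q)\tag{5}$$
form a WKB family with $\mathcal D=\emptyset$. Its sign is $(-1)^{w_2(P_X)}$, because $w_2$ is the obstruction to lifting the monodromy. Theorem 6 now applies.

Suppose $P$ is very stable. The homogeneous map $h$ has $h^{-1}(0)=\{0\}$, so it is finite. Its target has dimension $3g-3$. By Riemann–Roch, its source has dimension $3g-3+h^1(\mathrm{ad}P\otimes K)$. Hence $H^1(X,\mathrm{ad}P\otimes K)=0$ and $h$ is surjective. The vanishing of $H^1$ implies that $P$ admits a holomorphic connection, so both hypotheses hold. ∎

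### Proof of Theorem D

*Sufficiency.* The Hitchin map of the trivial bundle is
$$H^0(K)^3\to H^0(K^2),\qquad(a,b,c)\mapsto a^2+bc .$$
It is dominant if $g=2$ or if $X$ is not hyperelliptic. This is a known form of Noether's theorem, also used in [LM]. We recall the proof.

There is a reduced effective divisor $D$ of degree $g-2$ such that $|K-D|$ is a base-point-free pencil. For $g=2$ take $D=0$. For non-hyperelliptic $X$, this follows from the general position theorem [ACGH, Chapter III]. By Riemann–Roch, $h^0(D)=1$. Let $b,c$ be a basis of $H^0(K-D)$, and choose $a\in H^0(K)$ vanishing at no point of $D$.

By the base-point-free pencil trick, $bH^0(K)+cH^0(K)$ has dimension $2g-h^0(D)=2g-1$. It therefore equals $H^0(K^2(-D))$. The restriction $H^0(K)\to K|_D$ has two-dimensional kernel, so it is onto. Hence $aH^0(K)$ maps onto $K^2|_D$. It follows that the differential of $a^2+bc$ at $(a,b,c)$ is onto.

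Now use (5) with $\nabla_X=d$. This gives WKB families of holomorphic $\mathfrak{sl}_2$-systems whose domains cover a dense subset of $\mathcal Q$. The second part of Theorem 6 shows that every non-elementary $\rho$ is densely realized.

*Necessity.* Suppose $dY=AY$ has irreducible elementary monodromy $\rho$. Then $\rho$ either is conjugate into $\mathrm{SU}(2)$ or preserves a pair of lines.

In the first case, choose a fundamental matrix with $Y(\gamma x)=Y(x)\rho(\gamma)^{-1}$ and $\rho$ unitary. The function $\operatorname{tr}(YY^*)$ descends to $X$, and its Laplacian in a local coordinate is $4\operatorname{tr}(Y'Y'^*)\ge0$. By compactness it is constant, so $Y'=0$. Thus $A=0$, contradicting irreducibility.

In the second case, the pulled-back system on an unramified double cover has a flat line subbundle. This subbundle has degree zero and lies in a trivial bundle, so it is a constant line in $\mathbb C^2$. That line is invariant under $A$. Thus $\rho$ is reducible, again a contradiction. ∎

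### Proof of Corollary E

The group $\Gamma$ contains two loxodromic elements with no common fixed point, and $\pi$ surjects onto the free group of rank two. So there is a non-elementary $\rho:\pi\to\Gamma$.

By Theorem D, a dense set of $X\in\mathcal M_g$ carry a system with a fundamental matrix $Y:\widetilde X\to\mathrm{SL}_2(\mathbb C)$ satisfying $Y(\gamma x)=Y(x)\rho(\gamma)^{-1}$. This matrix descends to a holomorphic map $f:X\to\mathrm{SL}_2(\mathbb C)/\Gamma$. The image of $f_*$ on fundamental groups is $\rho(\pi)$, which is nonabelian. Hence $f$ is nonconstant, and the normalization $X'$ of $f(X)$ has genus $g'\ge2$.

Suppose $X\to X'$ has degree at least two. By Riemann–Hurwitz, its degree is at most $g-1$, and it has at most $2g-2-2(2g'-2)$ branch values. Such surfaces $X$ therefore lie in finitely many algebraic families, each of dimension at most
$$3g'-3+2g-2-2(2g'-2)=2g-1-g'<3g-3 .$$
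They form a nowhere dense subset of $\mathcal M_g$. After removing it, we are left with a dense set of $X$ for which $X=X'$. ∎
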